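\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\cc}{\mathbf c}
\newcommand{\uu}{\mathbf u}
\newcommand{\bt}{\mathbf t}
\newcommand{\kk}{\mathsf k}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Manin's conjecture for the cubic hypersurfaces $x_1x_2x_3=F(\y)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Manin's conjecture, in its Hardy--Littlewood form, for the cubic
hypersurfaces
\[
x_1x_2x_3=F(y_1,\dots,y_n),
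\]
where $F$ is any absolutely irreducible integral cubic form. There is no
condition on the number of variables or on the singular locus of $F$. The
problem concerns the values of $F$ in a box of side $B$ to moduli of size
$B^2$. A large sieve inequality handles factorable moduli up to
$B^{2-\eps}$. The remaining gap is closed by showing that localised divisor
sums over these values vary slowly, uniformly at all scales.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $F\in\Z[y_1,\dots,y_n]$ be an absolutely irreducible cubic form, so that
$n\ge3$. We denote by $X_F\subset\mathbb P^{n+2}_\Q$ the cubic hypersurface
\begin{equation}\label{eq:X}
x_1x_2x_3=F(\y).
\end{equation}
If $F$ is nonsingular, then $X_F$ has exactly three singular points. In
general its singular locus can have codimension as small as $3$, however
large $n$ is.

We study the distribution of the rational points of $X_F$. Writing $|\cdot|$
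for the maximum norm, put
\[
N(B)=\#\{(\x,\y)\in\Z^{n+3}:\ |\x|,|\y|\le B,\ x_1x_2x_3=F(\y)\ne0\}.
\]
The locus $x_1x_2x_3=0$ is removed because it may contain linear spaces with
$\gg B^n$ points. The divisor class group of $X_F$ is generated by the
hyperplane class (see Section~\ref{s:constant}). The conjecture of Manin
\cite{FMT} therefore takes the form $N(B)\sim cB^n$, and one expects $c$ to
be the product of the local densities, as for smooth complete intersections
\cite{Peyre}.

Birch's theorem \cite{Birch} applies to cubic forms whose singular locus has
codimension greater than $16$, and Hooley \cite{Hooley9} treated nonsingular
forms in nine variables. With fewer variables only special forms have been
accessible, such as the sums of two norm forms and a cube of Birch,
Davenport and Lewis \cite{BDL}. Six variables is the square-root barrier of
the circle method. At this barrier there are asymptotic formulae for the
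toric cubic $x_1x_2x_3=y_1y_2y_3$ \cite{BT}, for the cubic of Blomer,
Br\"udern and Salberger \cite{BBS}, for the symmetric determinant, and for
the form $x_1y_1^2+x_2y_2^2+x_3y_3^2$. The last is a recent result of
Browning, Munshi and Wang \cite{BMW}, whose introduction surveys the subject.
Each of these four hypersurfaces has a singular locus of positive dimension.

For \eqref{eq:X} with $F$ nonsingular, the inequalities of Weyl and Cauchy
bound the extreme minor arcs by $B^{3n/4+3/2+\eps}$. This is useful only for
$n\ge7$, and it deteriorates when $F$ is singular. We treat the whole family
by one argument.

\begin{theorem}\label{t:main}
For every absolutely irreducible cubic form $F\in\Z[y_1,\dots,y_n]$ we have
\[
N(B)\sim\sigma_\infty\Big(\prod_p\sigma_p\Big)B^n\qquad(B\to\infty),
\]
where $\sigma_\infty$ and $\sigma_p$ are the local densities of
\eqref{eq:X}. The product converges absolutely and the constant is positive.
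\end{theorem}

\noindent\emph{Remark.} By M\"obius inversion, the number of rational points
of $X_F$ with $x_1x_2x_3\ne0$ and height at most $B$ is asymptotic to
$N(B)/(2\zeta(n))$. The proof gives no explicit error term. It also does not
allow $x_1x_2x_3$ to be replaced by the norm form of a cubic field.

\medskip
The theorem rests on an estimate for sums of the shape
\begin{equation}\label{eq:model}
\sum_{|\y|\le B}\#\{(d_1,d_2):\ d_1d_2\mid F(\y),\ d_1\asymp B,\ d_2\asymp B\}.
\end{equation}
For binary forms, lattice methods give the level of distribution $B^2$ up to
logarithms (Greaves \cite{Greaves}, Daniel \cite{Daniel}). For nonsingular
forms in $n\ge3$ variables, Deligne's bounds give only $B^{2n/(n+1)}$. Thus
additional variables do not bring \eqref{eq:model} within range.

We first reach $d_1,d_2\le B^{1-\eps}$ by a large sieve inequality for the
exponential sums attached to $F$. Large sieve hypotheses for such families
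were studied by Wang \cite{Wang}. Our inequality uses Salberger's dimension
growth theorem \cite{Salberger} and a dilation by primes, similar to a device
in Heath-Brown's quadratic large sieve \cite{HB95}.

It remains to pass from $B^{1-\eps}$ to $B$. Hooley \cite{Hooley57} showed
how to remove the divisors near a critical point by sorting integers
according to their number of prime factors. His idea was applied to binary
forms by Heath-Brown \cite{HB03} and by La Bret\`eche and Tenenbaum
\cite{BT13}. In those works a Dirichlet character supplies the cancellation
and the gap is a power of $\log B$. Here there is no character, and the gap
is only known to be $B^{o(1)}$. We obtain cancellation by comparing averages
over windows of two consecutive lengths $T$ and $2T$ in the variables
$\log d_i$. The difference is bounded by a power of $T/\log B$, with no other
logarithmic factor, and so it can be summed over all $T\le\eps\log B$.

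\section{Estimates for localised divisor sums}

Throughout, $B$ is large and $L=\log B$. Implied constants may depend on $F$
and on the arbitrarily small number $\eps>0$. We write $e(t)=e^{2\pi it}$ and
$\widehat w(\boldsymbol\xi)=\int w(\y)e(-\boldsymbol\xi\cdot\y)\dd\y$, and we
fix
\[
\delta=\frac1{100n},\qquad \gamma=\frac\delta8 .
\]
Put
\[
g(q)=q^{-n}\#\{\y\bmod q:\ q\mid F(\y)\},\qquad
\mathfrak S=\prod_p\Big(1-\frac1p\Big)^2\sum_{\nu\ge0}(\nu+1)g(p^\nu).
\]

We use weights $w:\R^n\to\R_{\ge0}$, which may depend on $B$, under one or
both of the following hypotheses.
\begin{itemize}
\item[(W1)] The function $w$ is smooth and supported in $[-2,2]^n$, and for
every $j\ge0$ its derivatives of order $j$ are $O_j(L^{9j})$.
\item[(W2)] There is a number $\lambda$ with $L^{-9}\le\lambda\ll1$ such that
$\lambda\le|F|\le8\lambda$ on the support of $w$.
\end{itemize}
Set $I(w)=\int w$ and $V(w)=I(w)+L^{-3}$, and define
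\[
R_w(q)=\sum_{\substack{\y\in\Z^n\\ F(\y)\ne0,\ q\mid F(\y)}}w(\y/B)
-g(q)I(w)B^n .
\]

\begin{theorem}\label{t:level}
Suppose that $w$ satisfies {\rm(W1)}.
\begin{itemize}
\item[(a)] We have $\sum_{q\le B^{1+\delta}}|R_w(q)|\ll B^{n-\delta}$.
\item[(b)] If $0<\eta<1$ and $|\alpha_a|,|\beta_b|\le1$, then
\[
\sum_{a,b\le B^{1-\eta}}\alpha_a\beta_bR_w(ab)\ll_\eta B^{n-\eta/50}.
\]
\end{itemize}
\end{theorem}

We record the positions of the divisors in a measure $\mu_w$ on $\R^2$,
defined by
\[
\int f\dd\mu_w=B^{-n}\sum_{F(\y)\ne0}w(\y/B)
\sum_{\substack{d_1,d_2\ge1\\ d_1d_2\mid F(\y)}}
f\Big(\log\frac{d_1}B,\log\frac{d_2}B\Big).
\]
Fix a real even Schwartz function $\phi$ such that $\widehat\phi$ equals $1$
on $[-1,1]$ and is supported in $[-2,2]$. Put $\phi_T(t)=T^{-1}\phi(t/T)$ and
\[
M(T,\uu)=\int\phi_T(t_1-u_1)\phi_T(t_2-u_2)\dd\mu_w(\bt).
\]
The next result is the main step. Its proof uses only part (a) of
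Theorem~\ref{t:level}.

\begin{theorem}\label{t:scale}
If $w$ satisfies {\rm(W1)}, then
\begin{equation}\label{eq:mass}
\mu_w(\R^2)\ll V(w)L^2 .
\end{equation}
Let $T_0>0$. If $w$ also satisfies {\rm(W2)}, then for $T_0\le T\le L$ and
$|\uu|\le\gamma L$ we have
\begin{equation}\label{eq:scale}
M(T,\uu)-M(2T,\uu)\ll_{T_0}V(w)(T/L)^{1/40}.
\end{equation}
\end{theorem}

Together, these two theorems evaluate \eqref{eq:model}.

\begin{theorem}\label{t:local}
Suppose that $w$ satisfies {\rm(W1)} and {\rm(W2)}.
\begin{itemize}
\item[(a)] For $|\uu|\le\gamma L/2$ we have $\mu_w(\uu+[0,1]^2)\ll V(w)$.
\item[(b)] If $w$ is independent of $B$ and $f\in C_c(\R^2)$, then
\[
\lim_{B\to\infty}\int f\dd\mu_w=\mathfrak S\,I(w)\int_{\R^2}f(\bt)\dd\bt .
\]
\end{itemize}
\end{theorem}

\section{Properties of the function $g$}

The function $g$ is multiplicative. The following bounds hold whatever the
singularities of $F$.

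\begin{lemma}\label{l:g}
\begin{itemize}
\item[(a)] We have $g(p)=p^{-1}+O(p^{-3/2})$.
\item[(b)] For every $A\ge0$ we have
$\sum_{\nu\ge2}\nu^Ap^{\nu/12}g(p^\nu)\ll_Ap^{-3/2}$.
\item[(c)] The set $\{\y\in[-2,2]^n:|F(\y)|\le\lambda\}$ has volume
$O(\lambda^{1/3})$.
\end{itemize}
\end{lemma}

\begin{proof}
The form $F$ remains absolutely irreducible modulo all but finitely many
primes, so (a) is the Lang--Weil estimate \cite{LW}. For the same reason $F$
has $O(p^{n-2})$ singular zeros in $\mathbb F_p^n$. Hensel's lemma now gives
$g(p^\nu)\le g(p^2)\ll p^{-2}$ for $\nu\ge2$.

After a unimodular substitution, the coefficient of $y_1^3$ in $F$ is
nonzero. Fix the other variables and factor $F$ as a polynomial in $y_1$. At
any place, $|F|\le\lambda$ forces $y_1$ to lie within $O(\lambda^{1/3})$ of
one of the three roots. This proves (c) and the bound
$g(p^\nu)\ll p^{-\nu/3}$. For (b), use $g(p^\nu)\ll p^{-2}$ when $\nu\le6$
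and $g(p^\nu)\ll p^{-\nu/3}$ when $\nu\ge7$.
\end{proof}

In particular $\mathfrak S$ converges absolutely and is positive. We also
have $g(q)\ll q^{-1+\eps}$ for squarefree $q$.

\begin{lemma}\label{l:mean}
For fixed $a_1,a_2>0$ we have
\[
\sum_{d_1\le B^{a_1}}\sum_{d_2\le B^{a_2}}g(d_1d_2)
=(\mathfrak Sa_1a_2+o(1))L^2 .
\]
\end{lemma}

\begin{proof}
Write $g(d_1d_2)=\sum_{e_if_i=d_i}k(e_1,e_2)/(f_1f_2)$. The function $k$ is
multiplicative, with local generating series
\[
(1-U_1/p)(1-U_2/p)\sum_{\nu_1,\nu_2\ge0}g(p^{\nu_1+\nu_2})U_1^{\nu_1}U_2^{\nu_2}.
\]
By Lemma~\ref{l:g}, the absolute values of its nonconstant coefficients have
sum $O(p^{-3/2})$. Hence $\sum|k|<\infty$ and $\sum k=\mathfrak S$. Sum over
$f_1,f_2$, divide by $L^2$, and apply dominated convergence.
\end{proof}

We shall also need a bound for the integral zeros of $F$. Salberger
\cite[Theorem~0.1]{Salberger} proved that an integral projective variety $Y$
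over $\Q$ of degree at least $2$ has $O_{Y,\eps}(H^{\dim Y+\eps})$ rational
points of height at most $H$. Since $n\ge3$, summing over multiples of
primitive vectors gives
\begin{equation}\label{eq:dg}
\#\{\z\in\Z^n:\ |\z|\le H,\ F(\z)=0\}\ll H^{n-2+\eps}\qquad(H\ge1).
\end{equation}

\section{Proof of Theorem \ref{t:level}}

\subsection{A large sieve inequality}

For $\cc\in\Z^n$ put
\[
S_d(\cc)=d^{-n}\sum_{\substack{\y\bmod d\\ d\mid F(\y)}}e(\cc\cdot\y/d).
\]
We have $|S_d(\cc)|\le S_d(\mathbf 0)=g(d)$. As $F$ is homogeneous,
\begin{equation}\label{eq:S}
S_{dd'}(\cc)=S_d(\cc)S_{d'}(\cc)\ \text{ if }(d,d')=1,\qquad
S_d(m\cc)=S_d(\cc)\ \text{ if }(m,d)=1 .
\end{equation}
In the next two lemmas $D\ge1$, the sequence $(\alpha_d)$ is supported on the
squarefree integers in $(D/2,D]$, and
\[
A(\cc)=\sum_d\alpha_dS_d(\cc),\qquad \|\alpha\|^2=\sum_d|\alpha_d|^2 .
\]

\begin{lemma}\label{l:ls}
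We have $\sum_{|\cc|\le D}|A(\cc)|^2\ll D^{-1+\eps}\|\alpha\|^2$.
\end{lemma}

\begin{proof}
Majorise the condition $|\cc|\le D$ by $W(\cc/D)$, where $W\ge0$ is a
Schwartz function with $\widehat W$ compactly supported. Expanding the square
and applying Poisson summation gives the bound
\[
\ll D^{-n}\sum_{d,d'}|\alpha_d\alpha_{d'}|P(d,d').
\]
Here $P(d,d')$ counts the pairs $(\y/d,\y'/d')$, up to simultaneous
translation by $\Z^n$, such that
\[
\y,\y'\in\Z^n,\qquad d\mid F(\y),\qquad d'\mid F(\y'),\qquad
|\y/d-\y'/d'|\ll1/D .
\]
Since $P$ is symmetric, it suffices to show that
$\sum_{d'}P(d,d')\ll D^{n-1+\eps}$ for each $d$.

Fix $s=(d,d')$, for which there are $O(D^\eps)$ choices. Write $d=sa$ and
$d'=sa'$, so that $a'\le2a$, and put $\z=a'\y-a\y'$. Then $|\z|\ll a$, and
homogeneity gives $aa'\mid F(\z)$.

Suppose that $a'$ and $\z$ are given. Then $\y$ is determined modulo $a$.
Since $(s,a)=1$ and $s\mid F(\y)$, there are $O(s^{n-1}D^\eps)$ choices for
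$\y$ modulo $d$, and each determines the pair.

It remains to count the pairs $(a',\z)$. There are $O(a^{n-1}D^\eps)$ vectors
$|\z|\ll a$ with $a\mid F(\z)$. If $F(\z)\ne0$, the divisor bound leaves
$O(D^\eps)$ values of $a'$. If $F(\z)=0$, there are $O(a)$ values of $a'$,
but only $O(a^{n-2+\eps})$ vectors $\z$, by \eqref{eq:dg}. Both cases
contribute $O((sa)^{n-1}D^\eps)$, as required.
\end{proof}

\begin{lemma}\label{l:dil}
For $1\le C\le D$ we have
$\sum_{0<|\cc|\le C}|A(\cc)|^2\ll CD^{-2+\eps}\|\alpha\|^2$.
\end{lemma}

\begin{proof}
Put $P=D/C$. By Lemma~\ref{l:ls} we may assume that $P\ge2$. For a prime
$p\in(P/2,P]$, the relations \eqref{eq:S} give
\[
A(\cc)=A(p\cc)+\big(S_p(\cc)-g(p)\big)A_p(\cc),\qquad
A_p(\cc)=\sum_{d}\alpha_{pd}S_d(\cc).
\]
The factor in front of $A_p$ is $O(1/p)$. Since $C\le D/p$, Lemma~\ref{l:ls}
applies to $A_p$, and so
\[
\sum_{0<|\cc|\le C}|A(\cc)|^2\ll\sum_{0<|\cc|\le C}|A(p\cc)|^2
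+\frac{D^\eps}{pD}\|\alpha\|^2 .
\]
Average over the $\gg P/\log P$ primes $p$. A nonzero vector of norm at most
$D$ can be written as $p\cc$ in $O(\log D)$ ways. Another application of
Lemma~\ref{l:ls} completes the proof.
\end{proof}

\subsection{Removal of large squarefull parts}

Let $r(q)$ denote the product of the prime powers $p^\nu\parallel q$ with
$\nu\ge2$.

\begin{lemma}\label{l:sq}
Let $0<\eta<1$ and $2\le R\le B^{1/2}$. Let $\mathcal Q$ be the set of
$q\le B^2$ such that $r(q)>R$ and every prime factor of $r(q)$ is at most
$B^{1-\eta}$. Then
\[
\sum_{q\in\mathcal Q}|R_w(q)|\ll B^{n+\eps}(R^{-1/12}+B^{-\eta}).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{l:g}(b), the sum of $g(r)$ over squarefull $r>R$ is
$O(R^{-1/12})$. This deals with the terms $g(q)I(w)B^n$. By the divisor bound,
it remains to count the $|\y|\le2B$ for which $r(q)\mid F(\y)$ for some
$q\in\mathcal Q$.

If all prime factors of $r(q)$ are at most $R^{1/2}$, then $r(q)$ has a
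squarefull divisor in $(R,R^2]$. As $R^2\le B$, this accounts for
$O(B^nR^{-1/12})$ vectors.

Otherwise $p^2\mid F(\y)$ for a prime $p\in(R^{1/2},B^{1-\eta}]$. The singular
zeros modulo $p$ give $O(B^n/p^2)$ vectors. If $\y=\y_0+p\z$, where $\y_0$ is
one of the $O(p^{n-1})$ nonsingular zeros, then $\z$ satisfies a nontrivial
linear congruence modulo $p$. This leaves $O((B/p)^{n-1}(1+B/p^2))$ values of
$\z$. Each $p$ therefore contributes $O(B^n/p^2+B^{n-1})$, and we sum over $p$.
\end{proof}

\subsection{End of the proof of Theorem \ref{t:level}}

Suppose that $Q/4<q\le Q\le B^3$, and put $C=QB^{-1+\eps}$. By Poisson
summation, (W1) and \eqref{eq:dg},
\begin{equation}\label{eq:poisson}
R_w(q)=B^n\sum_{0<|\cc|\le C}S_q(\cc)\widehat w(B\cc/q)+O(B^{n-2+\eps}).
\end{equation}
The function $t\mapsto\widehat w(Be^{-t}\cc)$ and its first two derivatives
are $O(B^\eps)$, uniformly in $\cc$. Multiplying it by a smooth cutoff and
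using Fourier inversion, we obtain for $Q/4<q\le Q$
\begin{equation}\label{eq:sep}
\widehat w(B\cc/q)=\int_\R\chi_{\cc}(v)q^{iv}\dd v,\qquad
\chi_{\cc}(v)\ll\frac{B^\eps}{1+v^2}.
\end{equation}
The factor $q^{iv}$ will be absorbed into the coefficients. We may assume
$C\ge1$, since otherwise the sum in \eqref{eq:poisson} is empty.

For (a), take $R=B^{1/8}$. Lemma~\ref{l:sq} with $\eta=1/3$ shows that the
moduli with $r(q)>R$ contribute $O(B^{n-1/96+\eps})$. Write the others as
$q=rd$, where $r=r(q)\le R$ is fixed and $d\in(D/2,D]$ is squarefree and
coprime to $r$. Take $Q=rD$, and let $\alpha_d$ be the sign of $R_w(rd)$.
Then $C\le D$ and $C\ll B^{\delta+\eps}$. Using $|S_r|\le1$, Cauchy's
inequality and Lemma~\ref{l:dil}, we bound the contribution of the sum in
\eqref{eq:poisson} by
\[
B^{n+\eps}C^{n/2}(C/D)^{1/2}\ll B^{n+n\delta/2+\eps}(R/B)^{1/2}.
\]
The sum over $r$ and dyadic $D$ is $O(B^{n-1/4})$. The error terms in
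\eqref{eq:poisson} contribute $O(B^{n-1+\delta+\eps})$. This proves (a).

For (b), take $R=B^{\eta/4}$. By Lemma~\ref{l:sq}, the terms with $r(ab)>R$
contribute $O(B^{n-\eta/48+\eps})$. The error terms in \eqref{eq:poisson}
contribute $O(B^{n-2\eta+\eps})$. In the remaining terms write $a=a_0a_1$ and
$b=b_0b_1$, where $a_0b_0=r(ab)=r$. There are $O(R^{1+\eps})$ pairs
$(a_0,b_0)$. For each of them, $a_1$ and $b_1$ run over squarefree integers
coprime to $r$ and to each other.

Restrict to $a_1\in(D_1/2,D_1]$ and $b_1\in(D_2/2,D_2]$, with
$D_i\le B^{1-\eta}$, and take $Q=rD_1D_2$. Then $C\le\min(D_1,D_2)$. Replace
$S_{ab}$ by $S_rS_{a_1}S_{b_1}$, insert \eqref{eq:sep}, and detect
$(a_1,b_1)=1$ by $\sum_{k\mid(a_1,b_1)}\mu(k)$. Cauchy's inequality and
Lemma~\ref{l:dil} give the bound
\[
B^{n+\eps}\sum_{k\le B}\Big(\frac C{kD_1}\Big)^{1/2}\Big(\frac C{kD_2}\Big)^{1/2}
\ll B^{n-1+\eps}r(D_1D_2)^{1/2}\ll RB^{n-\eta+\eps}.
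\]
The sum over $a_0,b_0,D_1,D_2$ is $O(B^{n-\eta/2+\eps})$, and (b) follows.
\qed

\section{Proof of Theorem \ref{t:scale}}

\subsection{An upper bound for sums over the cofactors}

Put $g_0(q)=g(q)q/\varphi(q)$, where $\varphi$ is Euler's function. Let $\kk$
be a random squarefree integer which contains each prime $p\le B$
independently, with probability
\[
\frac{g_0(p)}{1+g_0(p)}=\frac1p+O(p^{-3/2}).
\]
Writing $P^+(k)$ for the largest prime factor of $k$, we have for $f\ge0$
\begin{equation}\label{eq:random}
\sum_{P^+(k)\le B}\mu^2(k)g_0(k)f(k)\ll L\,\E f(\kk).
\end{equation}
Let $h$ be the multiplicative function given by
\[
h(p^\nu)=\sum_{j\ge0}(j+1)^2p^{j/12}g_0(p^{\nu+j})\qquad(\nu\ge1).
\]
Lemma~\ref{l:g} shows that
\begin{equation}\label{eq:h}
h(p)=p^{-1}+O(p^{-3/2}),\qquad\sum_{\nu\ge2}p^{\nu/12}h(p^\nu)\ll p^{-3/2}.
\end{equation}

The following lemma is proved by the method of Shiu \cite{Shiu} and Nair and
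Tenenbaum \cite{NT}; see \cite{CKPS} for a general version. We include a
proof because of the additional variable $d$.

\begin{lemma}\label{l:shiu}
Suppose that $w$ satisfies {\rm(W1)}. Let $0\le\beta(d)\ll1$ be supported on
$d\le B^{1+\delta/2}$. Let $f\ge0$ satisfy $f(1)\ll1$ and
$f(ab)\le\tau(a)^2f(b)$ whenever $(a,b)=1$. Then
\[
B^{-n}\sum_d\beta(d)\sum_{\substack{F(\y)\ne0\\ d\mid F(\y)}}
w(\y/B)f\Big(\frac{|F(\y)|}d\Big)
\ll I(w)\,\E f(\kk)\sum_d\beta(d)h(d)+B^{-\delta/100}.
\]
\end{lemma}

\begin{proof}
Put $Z=B^{\delta/8}$ and $z_j=Z^{2^{-j}}$, and choose $J$ with
$L\le z_J<L^2$. For $m=|F(\y)|/d$, let $m_j$ be the largest divisor of $m$
with $P^+(m_j)\le z_j$. Note that $f(m)\ll B^\eps$.

If $m_J>Z$, then $m$ has a divisor $E\in(Z,ZL^2]$ with $P^+(E)\le L^2$.
Inserting the factor $(E/Z)^{1/12}$ and using Lemma~\ref{l:g}, we find that
\[
\sum_{d,E}g(dE)\ll Z^{-1/12}L^{O(1)}\exp(O(L^{1/6})).
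\]
By Theorem~\ref{t:level}(a), these $m$ contribute $O(B^{-\delta/100})$.

For every other $m$, let $j\le J$ be the least index with $m_j\le Z$. All
prime factors of $m/m_j$ exceed $z_j$. Hence $f(m)\le\exp(C_12^j)f(m_j)$ for
a constant $C_1$, and $\exp(C_12^J)\ll B^\eps$. If $j=0$, put $E=m_0$ and
$\sigma=0$. If $j\ge1$, choose $E$ and $\sigma$ with
\[
m_j\mid E\mid m_{j-1},\qquad Z<E\le Z^2,\qquad
\sigma=\frac{2C_1+2}{\log z_{j-1}} .
\]
In both cases $E$ determines $m_j$, we have $\sigma\le1/12$, and
\begin{equation}\label{eq:rankin}
f(m)\ll\exp(-2^j)E^\sigma f(m_j).
\end{equation}

Fix $j,d,E$. Then $dE\mid F(\y)$, and $F(\y)$ has no prime factor $p\le z_j$
with $p\nmid dE$. Selberg's upper bound sieve \cite[Theorem~4.1]{HR}, applied
with the primes above a fixed constant, bounds the weighted number of such
$\y$ by
\[
\ll I(w)B^n\frac{g_0(dE)}{\log z_j}+\sum_{\ell\le z_j^2}3^{\omega(\ell)}|R_w(dE\ell)| .
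\]
Here $dE\ell\le B^{1+\delta}$. By Theorem~\ref{t:level}(a), the remainders
contribute $O(B^{-\delta+\eps})$ to the left side of the lemma.

For the main terms write $E=kE'$, where $k$ is the product of the primes
$p\le z_j$ with $p\parallel E$ and $p\nmid d$. Then
$f(m_j)\le\tau(E')^2f(k)$ and $g_0(dE)=g_0(k)g_0(dE')$. We claim that
\[
\sum_{E'}\tau(E')^2E'^{\sigma}g_0(dE')\ll h(d).
\]
Indeed, a prime with $p^\nu\parallel d$ and $\nu\ge1$ gives an Euler factor
at most $h(p^\nu)$. The other primes give $1+O(p^{-3/2})$ when $p\le z_j$,
and $1+O(1/p)$ when $z_j<p\le z_j^2$.

Next, expand $k^\sigma=\sum_{\ell\mid k}\prod_{p\mid\ell}(p^\sigma-1)$ and
use $f(k)\le4^{\omega(\ell)}f(k/\ell)$. By \eqref{eq:random},
\[
\sum_{P^+(k)\le z_j}\mu^2(k)g_0(k)f(k)k^\sigma
\ll L\,\E f(\kk)\prod_{p\le z_j}\big(1+4(p^\sigma-1)g_0(p)\big)\ll L\,\E f(\kk).
\]
Finally $L/\log z_j\ll2^j$, and the factor $\exp(-2^j)$ in \eqref{eq:rankin}
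makes the sum over $j$ converge.
\end{proof}

Take $f=\tau_3$ and let $\beta$ be supported at $d=1$. Since
$\E\tau_3(\kk)\ll L^2$, this proves \eqref{eq:mass}.

\subsection{Concentration of divisors}

In the rest of this section $T_0\le T\le L$ and
\[
\Lambda=L/T,
\]
and implied constants may depend on $T_0$. For a real Schwartz function
$\psi$ put
\[
G_m(v)=\sum_{d\mid m}\psi\Big(\frac{\log d}T-v\Big),\qquad
\Delta_\psi(m)=\sup_v|G_m(v)| .
\]
If $(a,b)=1$, then $G_{ab}$ is a sum of $\tau(a)$ translates of $G_b$. In
particular
\begin{equation}\label{eq:sub}
\Delta_\psi(ab)\le\tau(a)\Delta_\psi(b).
\end{equation}
Write $\kk=\kk'\kk''$, where $\kk'$ contains the primes $p\le e^T$ and
$\kk''$ the others. The two factors are independent, and $\E\tau(\kk')\ll T$.

The next lemma uses the moment method of Maier and Tenenbaum \cite{MT}; see
also \cite{HT}. La Bret\`eche and Tenenbaum \cite{BT12} proved the analogue
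of its second part for divisors twisted by a real character.

\begin{lemma}\label{l:delta}
Suppose that $\widehat\psi$ is supported in $[-2,2]$. Then
$\E\Delta_\psi(\kk'')\ll_\psi\Lambda^\eps$. If moreover $\widehat\psi$
vanishes on $[-\frac12,\frac12]$, then
$\E\Delta_\psi(\kk'')^2\ll_\psi\Lambda^\eps$.
\end{lemma}

\begin{proof}
Put $r=1$ in the first case and $r=2$ in the second. Fix a small $\theta>0$
and an even integer $q\ge6$ with $3^{2/q}\le1+\theta$; then $2/q\le\theta$.
Let $\xi_0$ be a large constant depending on $\theta,q,T_0$, and put
\[
\xi_i=\xi_0e^{i\theta},\qquad
\mathcal P_i=\{p:\ \xi_i<(\log p)/T\le\xi_{i+1}\}.
\]
We use the blocks with $\xi_{i+1}\le\Lambda$. The primes in $(e^T,B]$ outside
these blocks have bounded reciprocal sum. By \eqref{eq:sub} and independence
they cost only a constant factor, so we ignore them. Below, the constants in
$O(\theta)$ and $O(\theta^2)$ are absolute. The other constants may depend on
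$\theta$ and $q$.

Let $a_i$ be the product of the primes of $\kk$ in $\mathcal P_i$. By
Mertens' theorem,
\begin{equation}\label{eq:block}
\mathbb P(\omega(a_i)=1)\le\theta+\theta^2,\qquad
\E\big(\tau(a_i)^2\mathbf 1_{\omega(a_i)\ge2}\big)=O(\theta^2).
\end{equation}
Let $\rho_i$ be the law of $(\log a_i)/T$ conditional on $\omega(a_i)=1$.
Let $\rho_i^0$ be the probability measure $\dd\xi/(\theta\xi)$ on
$[\xi_i,\xi_{i+1}]$. By the prime number theorem, their distribution
functions differ by $O(\xi_i^{-3})$ on this interval. They agree outside it.
The density of $\rho_i^0$ has supremum and total variation $O(1/\xi_i)$.
Integration by parts therefore gives, for a fixed Schwartz function $\kappa$,
\begin{equation}\label{eq:rho}
\|\kappa*\rho_i\|_\infty\ll\xi_i^{-1},\qquad\text{and}\qquad
\|\kappa*\rho_i\|_1\ll\xi_i^{-1}\ \text{ if }\textstyle\int\kappa=0 .
\end{equation}

Condition on $m=a_0\cdots a_{i-1}$. Write $G=G_m$ and $M_j=\int|G|^j$, and
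let $M_j'$ be the corresponding integral for $ma_i$. Denote by $\E_1$ the
expectation over $a_i$ conditional on $\omega(a_i)=1$. Since
$G_{mp}(v)=G(v)+G(v-(\log p)/T)$, we have
\[
\E_1M_q'=2M_q+\sum_{j=1}^{q-1}\binom qj\int G^{q-j}\,(G^j*\rho_i).
\]
The Fourier transform of $G^j$ is supported in $[-2q,2q]$, so
$G^j=G^j*\kappa$ for a fixed Schwartz function $\kappa$. For
$r\le j\le q-r$, the first bound in \eqref{eq:rho} and H\"older's inequality
show that the $j$th integral is
\[
\ll\xi_i^{-1}M_jM_{q-j}\le\xi_i^{-1}M_r^{q/(q-r)}M_q^{(q-2r)/(q-r)} .
\]
When $r=2$ the terms $j=1$ and $j=q-1$ remain. In this case
$G=G*\kappa$ for a fixed even Schwartz function $\kappa$ of integral zero.
The second bound in \eqref{eq:rho} shows that these two integrals are
$O(M_q/\xi_i)$, and also that $\int G\,(G*\rho_i)\ll M_2/\xi_i$. When $r=1$
we have trivially $M_1'\le2M_1$. As $\xi_0$ is large, we obtain in both cases
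\[
\E_1M_r'\le(2+\theta)M_r,\qquad
\E_1M_q'\le3M_q+O\big(\xi_i^{-1}M_r^{q/(q-r)}M_q^{(q-2r)/(q-r)}\big).
\]
Raise the second inequality to the power $r/q$. By concavity and Young's
inequality,
\[
\E_1\big((M_q')^{r/q}\big)\le(1+2\theta)M_q^{r/q}+O(\xi_i^{\theta-1}M_r).
\]

Let $U_i$ and $W_i$ be the unconditional expectations of $M_r$ and
$M_q^{r/q}$ for $m=a_0\cdots a_{i-1}$. Using \eqref{eq:block}, we get
\[
U_{i+1}\le(1+\theta+O(\theta^2))U_i,\qquad
W_{i+1}\le(1+O(\theta^2))W_i+O(\xi_i^{\theta-1}U_i).
\]
Hence $U_i\ll\xi_i^{1+O(\theta)}$. There are at most
$\theta^{-1}\log\Lambda$ blocks, so $W_i\ll\Lambda^{O(\theta)}$. Finally
$G=G*\kappa$ implies $\|G\|_\infty\ll\|G\|_q$. The lemma follows on taking
$\theta$ small.
\end{proof}

\subsection{End of the proof of Theorem \ref{t:scale}}

Let $\psi=\phi-\phi_2$. Its Fourier transform is supported in
$\frac12\le|\xi|\le2$, and $\phi_T(t)-\phi_{2T}(t)=T^{-1}\psi(t/T)$. For
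positive integers with $d_1d_2d_3=|F(\y)|$, put
\[
u_3=\log\lambda-u_1-u_2,\qquad s_i=\frac{\log(d_i/B)-u_i}T\quad(1\le i\le3).
\]
We change the scale in one coordinate at a time. By symmetry, it suffices to
bound
\[
\Sigma=\frac1{B^nT^2}\sum_{\y}w(\y/B)\sum_{d_1d_2d_3=|F(\y)|}\psi(s_1)\tilde\phi(s_2),
\qquad\tilde\phi\in\{\phi,\phi_2\}.
\]
Put $K(s)=(1+|s|)^{-3}$. Hypothesis (W2) gives $s_1+s_2+s_3=O(1)$, and so
\begin{equation}\label{eq:kernel}
\psi(s_1)\tilde\phi(s_2)\ll K(s_1)^2K(s_2)^2\ll K(s_i)K(s_2)\qquad(i=1,3).
\end{equation}

Call $d_i$ \emph{central} if $|s_i|\le\gamma\Lambda$. Since
$|u_i|\le3\gamma L$, a central $d_i$ lies in
$[B^{1-\delta/2},B^{1+\delta/2}]$. By \eqref{eq:kernel} and \eqref{eq:mass},
the terms in which some $d_i$ is not central contribute, in absolute value,
\begin{equation}\label{eq:remote}
\ll T^{-2}\Lambda^{-3}V(w)L^2=V(w)\Lambda^{-1}.
\end{equation}

Let $\omega_T(d)$ be the number of primes $p>e^T$ dividing $d$. For fixed
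$0<y\le1$ and each $i$, we claim that
\begin{equation}\label{eq:outer}
\frac1T\sum_{d_i\text{ central}}K(s_i)h(d_i)y^{\omega_T(d_i)}\ll\Lambda^{y-1}.
\end{equation}
We use \cite[Theorem~01]{HT}. It states that a multiplicative function
$f\ge0$ with $\sum_{p\le x}f(p)\log p\ll x$ and
$\sum_p\sum_{\nu\ge2}f(p^\nu)p^{-\nu}\log p^\nu\ll1$ satisfies
\[
\sum_{d\le x}f(d)\ll\frac x{\log x}\sum_{d\le x}\frac{f(d)}d .
\]
By \eqref{eq:h} this applies to $f(d)=d\,h(d)y^{\omega_T(d)}$. It gives
$\sum_{x<d\le2x}h(d)y^{\omega_T(d)}\ll\Lambda^{y-1}$ for
$B^{1/2}\le x\le B^2$, and \eqref{eq:outer} follows by dyadic summation.

Now put $m=d_1d_3=|F(\y)|/d_2$ and
\[
\varpi(m)=\sum_{p>e^T}\min(v_p(m),2)\ \ge\ \omega_T(d_1)+\omega_T(d_3).
\]
Write $\Sigma=\Sigma_++\Sigma_-$, according as
$\varpi(m)\ge\frac32\log\Lambda$ or not. In what follows, the error term of
Lemma~\ref{l:shiu} is negligible because $V(w)\ge L^{-3}$.

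\smallskip
\emph{The sum $\Sigma_+$.} By \eqref{eq:remote} we may assume that $d_2$ is
central. The sum over $d_1\mid m$ is complete, so it is at most
$\Delta_\psi(m)$ in absolute value. Bound the indicator of the condition on
$m$ by $(6/5)^{\varpi(m)}\Lambda^{-\frac32\log\frac65}$. We apply
Lemma~\ref{l:shiu} with $d=d_2$ and $f(m)=\Delta_\psi(m)(6/5)^{\varpi(m)}$.
By \eqref{eq:sub}, Cauchy's inequality and the second part of
Lemma~\ref{l:delta},
\[
\E f(\kk)\le\E\tau(\kk')\,\big(\E\Delta_\psi(\kk'')^2\big)^{1/2}
\big(\E(36/25)^{\omega(\kk'')}\big)^{1/2}\ll T\Lambda^{11/50+\eps}.
\]
Using \eqref{eq:outer} with $y=1$, we conclude that
\[
\Sigma_+\ll V(w)\Lambda^{\frac{11}{50}-\frac32\log\frac65+\eps}\ll V(w)\Lambda^{-1/20}.
\]

\smallskip
\emph{The sum $\Sigma_-$.} In each term we have
$\omega_T(d_i)<\frac34\log\Lambda$ for $i=1$ or $i=3$. Fix this index and
take absolute values, using \eqref{eq:kernel}. By \eqref{eq:remote} we may
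assume that $d_i$ is central. Bound the indicator of the condition on $d_i$
by $(3/4)^{\omega_T(d_i)}\Lambda^{\frac34\log\frac43}$.

We now make $d_i$ the outer variable. Choose a Schwartz function $\psi_0\ge0$
with $\psi_0\ge1$ on $[0,1]$ and with $\widehat\psi_0$ supported in $[-2,2]$.
Then
\[
\sum_{d_2\mid F(\y)/d_i}K(s_2)\ll\Delta_{\psi_0}(|F(\y)|/d_i).
\]
The first part of Lemma~\ref{l:delta} gives
$\E\Delta_{\psi_0}(\kk)\ll T\Lambda^\eps$. By Lemma~\ref{l:shiu} with $d=d_i$,
and \eqref{eq:outer} with $y=3/4$,
\[
\Sigma_-\ll V(w)\Lambda^{\frac34\log\frac43-\frac14+\eps}\ll V(w)\Lambda^{-1/40}.
\]
This proves \eqref{eq:scale}.
\qed

\section{Proof of Theorem \ref{t:main}}

\subsection{Proof of Theorem \ref{t:local}}

Write $V=V(w)$. From \eqref{eq:mass} we have, for all $T$ and $\uu$,
\begin{equation}\label{eq:trivial}
M(T,\uu)\ll VL^2T^{-2},\qquad\nabla_{\uu}M(T,\uu)\ll VL^2T^{-3}.
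\end{equation}
Let $f$ be a Schwartz function on $\R^2$ with $\widehat f$ compactly
supported. There is a constant $T_0>0$ such that
$f=f*(\phi_T\otimes\phi_T)$ for all $T\le2T_0$. Choose $T_1\in[T_0,2T_0]$ of
the form $2^{-j}L$. Then
\begin{equation}\label{eq:reproduce}
\int f\dd\mu_w=\int f(\uu)M(T_1,\uu)\dd\uu .
\end{equation}
If $T_0\le T\le T'\le L$ are both of the form $2^{-j}L$, then summing
\eqref{eq:scale} gives
\begin{equation}\label{eq:chain}
M(T,\uu)-M(T',\uu)\ll V(T'/L)^{1/40}\qquad(|\uu|\le\gamma L).
\end{equation}

Taking $T'=L$ shows that $M(T_1,\uu)\ll V$ for $|\uu|\le\gamma L$. Apply
\eqref{eq:reproduce} to the translates of a fixed $f\ge0$ with $f\ge1$ on
$[0,1]^2$. The range $|\uu|>\gamma L$ is negligible by \eqref{eq:trivial} and
the decay of $f$. This proves (a).

For (b), let $w$ be fixed. Let $\theta$ be a small number of the form
$2^{-j}$, and put $\uu^*=(-\theta^4L,-\theta^4L)$. Suppose that
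$|\uu|\le L^{1/2}$ and that $B$ is large in terms of $\theta$. Using
\eqref{eq:chain}, then \eqref{eq:trivial}, and then \eqref{eq:chain} again,
we obtain
\begin{align*}
M(T_1,\uu)&=M(\theta L,\uu)+O(\theta^{1/40})\\
&=M(\theta L,\uu^*)+O(\theta^{1/40})\\
&=M(\theta^5L,\uu^*)+O(\theta^{1/40}),
\end{align*}
with implied constants independent of $\theta$.

Put $\eta=\theta^4/2$. In $M(\theta^5L,\uu^*)$, the kernel is
$O(\theta^{11}(\theta^5L)^{-2})$ when $\max(d_1,d_2)>B^{1-\eta}$. By
\eqref{eq:mass} these terms contribute $O(\theta)$. By
Theorem~\ref{t:level}(b), the other terms have sum
\[
I(w)\sum_{d_1,d_2\le B^{1-\eta}}g(d_1d_2)
\prod_{i=1}^2\phi_{\theta^5L}\big(\log d_i-(1-\theta^4)L\big)+o(1).
\]
By Lemma~\ref{l:mean}, as $B\to\infty$ this tends to
\[
\mathfrak S\,I(w)\Big(\int_0^{1-\eta}\phi_{\theta^5}(a-1+\theta^4)\dd a\Big)^2
=\mathfrak S\,I(w)+O(\theta).
\]
Since $\theta$ is arbitrary, $M(T_1,\uu)\to\mathfrak S\,I(w)$ uniformly for
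$|\uu|\le L^{1/2}$. By \eqref{eq:reproduce} and \eqref{eq:trivial}, the limit
in (b) holds for every Schwartz function with compactly supported Fourier
transform.

Now let $f\in C_c(\R^2)$. The functions $f_T=f*(\phi_T\otimes\phi_T)$ are of
the type just treated, and $\sup_{\bt}(1+|\bt|)^3|f(\bt)-f_T(\bt)|\to0$ as
$T\to0$. Part (a) and \eqref{eq:mass} give
$\int(1+|\bt|)^{-3}\dd\mu_w\ll1$. The limit therefore holds for $f$ as well.
\qed

\subsection{End of the proof of Theorem \ref{t:main}}

Let $\nu_B$ be the measure on $\R^n\times\R^2$ which gives mass $B^{-n}$ to
each point
\[
\big(\y/B,\ \log(d_1/B),\ \log(d_2/B)\big),\qquad
\y\in\Z^n,\quad F(\y)\ne0,\quad d_1d_2\mid F(\y).
\]
Each triple $(\y,d_1,d_2)$ gives four solutions of \eqref{eq:X} with
$|x_1|=d_1$ and $|x_2|=d_2$. Thus $N(B)=4B^n\nu_B(\Omega)$, where
\[
\Omega=\{(\y,\bt):\ |\y|\le1,\ F(\y)\ne0,\ t_1\le0,\ t_2\le0,\
t_1+t_2\ge\log|F(\y)|\}.
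\]
By Theorem~\ref{t:local}(b) and a partition of unity, $\nu_B$ converges
vaguely to $\mathfrak S$ times Lebesgue measure on
$\{|\y|<2,\ F(\y)\ne0\}\times\R^2$. For $\lambda_0>0$, the subset of $\Omega$
where $|F|\ge\lambda_0$ is compact and has boundary of measure zero. Its
$\nu_B$-measure therefore tends to $\mathfrak S$ times its volume.

It remains to treat the small values of $F$. For
$L^{-9}\le\lambda\le\lambda_0$, the set
$\{|\y|\le1,\ 2\lambda\le|F|\le4\lambda\}$ has a majorant
$w(\y)=w_0(\y)w_1(F(\y)/\lambda)$ satisfying (W1) and (W2), with $w_0$ and
$w_1$ fixed. By Lemma~\ref{l:g}(c) we have $V(w)\ll\lambda^{1/3}$. The
corresponding values of $\bt$ are covered by $O(\log^2(1/\lambda))$ unit
squares within $O(\log L)$ of the origin. By Theorem~\ref{t:local}(a) this
range contributes $O(\lambda^{1/3}\log^2(1/\lambda))$. The sum over dyadic
$\lambda$ is $O(\lambda_0^{1/4})$.

The remaining set, where $|F|\le4L^{-9}$, has a majorant satisfying (W1) with
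$V(w)\ll L^{-3}$. By \eqref{eq:mass} it contributes $O(1/L)$. Letting
$B\to\infty$ and then $\lambda_0\to0$, we obtain
\begin{equation}\label{eq:final}
\lim_{B\to\infty}\frac{N(B)}{B^n}=4\,\mathfrak S\operatorname{vol}(\Omega)
=2\,\mathfrak S\int_{|\y|\le1,\ |F(\y)|\le1}\log^2|F(\y)|\dd\y>0 .
\end{equation}

\section{The leading constant}\label{s:constant}

We finish by identifying the factors in \eqref{eq:final}. The real density
$\sigma_\infty$ is the volume of the part of \eqref{eq:X} with
$|\x|,|\y|\le1$ for the Leray measure $\dd x_1\dd x_2\dd\y/|x_1x_2|$. The
substitution $|x_i|=e^{t_i}$ gives $\sigma_\infty=4\operatorname{vol}(\Omega)$.

The $p$-adic density is
\[
\sigma_p=\lim_{k\to\infty}p^{-k(n+2)}
\#\{(\x,\y)\bmod p^k:\ x_1x_2x_3\equiv F(\y)\bmod p^k\}.
\]
For $\nu<k$, the proportion of pairs $(x_1,x_2)$ with $v_p(x_1x_2)=\nu$ is
$(1-1/p)^2(\nu+1)p^{-\nu}$. For such a pair there are $p^\nu$ values of $x_3$
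if $p^\nu\mid F(\y)$, and none otherwise. The pairs with $p^k\mid x_1x_2$
contribute $O(kg(p^k))$, which tends to $0$ by Lemma~\ref{l:g}. Hence
\[
\sigma_p=\Big(1-\frac1p\Big)^2\sum_{\nu\ge0}(\nu+1)g(p^\nu),
\]
and $\prod_p\sigma_p=\mathfrak S$. This completes the proof of
Theorem~\ref{t:main}.

We also justify the statement about the class group made in the introduction.
In the domain $\overline\Q[\x,\y]/(x_1x_2x_3-F)$ the elements $x_1$ and $x_2$
are prime, because $F$ is absolutely irreducible. Inverting them gives a
localisation of a polynomial ring. By Nagata's criterion the domain is
factorial, so the class group of $X_F$ is generated by the hyperplane class.
The anticanonical class is $n$ times this generator. The count of rational
points of height at most $B$ with $x_1x_2x_3\ne0$ is asymptotic to
\[
\frac{\sigma_\infty}2\prod_p(1-p^{-n})\sigma_p\cdot B^n,
\]
which is the expression that Peyre's formula \cite{Peyre} gives for smooth
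hypersurfaces.

\end{document}
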